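\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\be}{\boldsymbol e}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\dd}{\,\mathrm d}

\allowdisplaybreaks

\begin{document}

\title{On axially symmetric supporting cones and the conjecture of Bianchi and Gruber}
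\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1987, G.~Bianchi and P.M.~Gruber conjectured that a convex body in $\R^n$, $n\geq3$, which looks centrally symmetric from every point of a surrounding hypersurface is an ellipsoid. We prove this for every convex body and every convex hypersurface, with no regularity assumptions. We also prove it for non-convex hypersurfaces of class $C^1$, assuming in dimension $3$ that the body is of class $C^1$ as well. The main tool is a monotonicity formula for an energy that measures how far a supporting cone is from being ellipsoidal. Finally, we show that the affine counterpart of the conjecture is false in every dimension $n\geq 3$.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

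The outline of a convex body $K\subset\R^n$, seen from a point $x\notin K$, is recorded by the \emph{supporting cone}
$$C_x:=\{x+t(z-x):z\in K,\ t\geq0\}.$$
The body looks centrally symmetric from $x$ if $C_x$ is \emph{axially symmetric}, i.e., invariant under the orthogonal reflection in some line through $x$. By the spectral theorem, an ellipsoid looks centrally symmetric from everywhere. \emph{Can any other body look centrally symmetric from all sides?}

G.~Bianchi and P.M.~Gruber \cite{BG} proved that $K$ is an ellipsoid if all its supporting cones with apexes on a surrounding hypersurface are ellipsoidal. They predicted that symmetry alone is enough:

\begin{conjecture}[{cf. \cite[Conjecture~2]{BG}, \cite[\S1]{MMJ}, \cite[\S3]{JMM}}]\label{con:BG}
Let $K\subset\R^n$, $n\geq3$, be a convex body enclosed by a closed hypersurface $S$. If $C_x$ is axially symmetric for every $x\in S$, then $K$ is an ellipsoid.
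\end{conjecture}

The conjecture has remained open even when $S$ is a Euclidean sphere, which is the form stated in \cite{MMJ}. P.M.~Gruber and T.~\'Odor \cite{GO} obtained the conclusion for bodies of class $C^4$ that look centrally symmetric from \emph{every} sufficiently close point. The case where each axis is normal to $S$ arises for billiard caustics, and was settled in that context by M.~Berger \cite{Berger} and P.M.~Gruber \cite{Gruber}. J.~Jer\'onimo-Castro, E.~Morales-Amaya, and D.J.~Verdusco-Hern\'andez \cite{JMV} treated the case where $S$ is a sphere and the axes are concurrent. Further partial results assume that $K$ is centrally symmetric and has flat shadow boundaries \cite{grazes,JMM}.

Recently, B.~Zawalski \cite{Z} characterized ellipsoids among sufficiently smooth bodies by flatness of the shadow boundaries created from $S$, and discussed Conjecture~\ref{con:BG} from the viewpoint of polarity. As he points out, symmetries of cones pass to affine symmetries of sections when they have a common fixed point. Here no such point is given, so the theory of centrally symmetric sections does not apply.

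Our main result confirms the conjecture for spheres and, more generally, for all convex hypersurfaces.

\begin{theorem}\label{thm:convex}
Let $K\subset\R^n$, $n\geq3$, be a convex body and let $S$ be the boundary of a convex body containing $K$ in its interior. If $C_x$ is axially symmetric for every $x\in S$, then $K$ is an ellipsoid.
\end{theorem}

\noindent Neither body is assumed to be smooth, strictly convex, or symmetric. In particular, the theorem of Gruber and \'Odor holds for all convex bodies. With a second argument, we can also dispense with the convexity of $S$:

\begin{theorem}\label{thm:general}
Let $K\subset\R^n$, $n\geq3$, be a convex body and let $S$ be a closed connected embedded hypersurface of class $C^1$, with $K$ in the bounded component of its complement. If $n=3$, assume also that $\partial K$ is of class $C^1$. If $C_x$ is axially symmetric for every $x\in S$, then $K$ is an ellipsoid.
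\end{theorem}

In \cite[Conjecture~2.1*]{Z} the problem is posed for strictly convex bodies with \emph{affinely} axially symmetric cones, i.e., cones invariant under a possibly oblique reflection in a line. In this form, it has a negative answer:

\begin{theorem}\label{thm:affine}
For every $n\geq3$ there exist a strictly convex body $K\subset\R^n$ with boundary of class $C^1$ and no center of symmetry, and a simplex containing $K$ in its interior, such that $C_x$ is affinely axially symmetric for every $x$ on the boundary of the simplex.
\end{theorem}

Unlike the main theorem of \cite{Z}, Theorem~\ref{thm:convex} has no local version (see \S\ref{sec:remarks}), so its proof has to be global. The axes of the cones are the gradient directions of a convex function $W$. To each symmetric cone we attach an origin-symmetric convex body of dimension $n-1$, and a linear invariant $\cE\geq0$ of this body that vanishes only for ellipsoids. We show that $\cE$ vanishes at the critical points of $W|_S$ and that, as long as $\cE$ is small, it cannot increase when $W$ increases. A maximum principle then gives $\cE\equiv0$. For non-convex $S$, this works only near the minimum of $W|_S$ and produces a single quadratic patch. We spread it over the whole boundary by means of B\'ezout's theorem and the Borsuk--Ulam theorem.

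%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Definitions and basic concepts}\label{sec:basic}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Until the end of \S\ref{sec:general}, $K$ and $S$ satisfy the assumptions of Theorem~\ref{thm:convex} or Theorem~\ref{thm:general}. We put $d:=n-1$. The letters $c,C$ denote positive constants that do not depend on the point of $S$ under consideration. We will use the following known result.

\begin{theorem}[{\cite[Theorem~2]{BG}}]\label{thm:BG}
Let $K\subset\R^n$, $n\geq3$, be a convex body in the interior of another convex body with boundary $S$. If $C_x$ is a cone over an ellipsoid for every $x\in S$, then $K$ is an ellipsoid.
\end{theorem}

\subsection{The potential}

Let $h$ be the support function of $K$, and let $H_\nu:=\{x:\langle x,\nu\rangle=h(\nu)\}$ be the supporting hyperplane with outer normal $\nu$. For $x\notin K$ define
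$$g_x(\nu):=\langle x,\nu\rangle-h(\nu),\qquad N_x:=\{\nu\in\R^n:g_x(\nu)\geq0\}.$$
Then $N_x$ is the polar cone of $C_x-x$. It is pointed and has non-empty interior. A unit vector $\nu$ lies on $\partial N_x$ if and only if $x\in H_\nu$, and in that case
\begin{equation}\label{eq:normal}x-z\text{ is an inner normal of }N_x\text{ at }\nu\text{ for every }z\in K\cap H_\nu.\end{equation}

\begin{definition}
The \emph{potential} of $K$ is the function $W(x):=\int_{\Sph^{n-1}}\max\{\langle x,\nu\rangle-h(\nu),0\}\dd\nu$.
\end{definition}

\noindent Up to normalization, this is the increase in mean width caused by adjoining $x$ to $K$. In the plane, its level sets are given by the classical string construction. The function $W$ is convex, vanishes exactly on $K$, and tends to infinity with $|x|$. Outside $K$ we have
$$\nabla W(x)=\int_{N_x\cap\Sph^{n-1}}\nu\dd\nu\in\Int N_x,\qquad\text{and we put}\qquad\be=\be(x):=\frac{\nabla W(x)}{|\nabla W(x)|}.$$

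\begin{lemma}\label{lem:W}
Locally on $\R^n\setminus K$, the set $N_x\cap\Sph^{n-1}$ and the vector $\nabla W(x)$ are Lipschitz functions of $x$, and
$$\langle\nabla W(x')-\nabla W(x),x'-x\rangle\geq c|x'-x|^2.$$
\end{lemma}

\begin{proof}
Write $x'-x=t\xi$ with $|\xi|=1$. We have $g_x(\nu+a\be)\geq g_x(\nu)+ag_x(\be)$ for $a\geq 0$, and $g_x(\be)>0$. Hence the boundary of $N_x\cap\Sph^{n-1}$ moves by at most $Ct$, which gives the Lipschitz bounds. The left-hand side of the inequality is the integral of $t|\langle\xi,\nu\rangle|$ over $(N_x\triangle N_{x'})\cap\Sph^{n-1}$. Since $\partial N_x$ lies in no hyperplane, $|\langle\xi,\nu\rangle|\geq c$ on a portion of $\partial N_x\cap\Sph^{n-1}$ of definite size. As $g_x$ is Lipschitz, the symmetric difference contains a one-sided collar of this portion of width $ct$.
\end{proof}

Every orthogonal symmetry of $N_x$ fixes $\nabla W(x)$. Thus for $x\in S$ the axis of $C_x$ has direction $\be$, and $N_x$ is invariant under
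$$R_x\nu:=2\langle\nu,\be\rangle\be-\nu.$$
Since $N_x$ is pointed, it follows that $\langle\nu,\be\rangle\geq c$ on $N_x\cap\Sph^{n-1}$.

\subsection{The silhouette and its energy}

\begin{definition}
The \emph{silhouette} $D_x$ of $K$ at $x\in S$ is the orthogonal projection of $N_x\cap\Sph^{n-1}$ onto $\be^\perp$.
\end{definition}

\noindent Since $\be\in N_x$, this is also the projection of the intersection of $N_x$ with the unit ball. Hence $D_x$ is an origin-symmetric convex body of dimension $d$. If it is an ellipsoid $\{q\leq1\}$, then $\partial N_x$ satisfies the quadratic equation $q(\nu-\langle\nu,\be\rangle\be)=|\nu|^2$, so $N_x$ and $C_x$ are ellipsoidal cones.

For an origin-symmetric convex body $D$ and a smooth point $y\in\partial D$, let $\bn=\bn(y)$ be the outer normal with $\langle\bn,y\rangle=1$, i.e., the gradient of the norm of $D$. Let $\mathfrak m$ be the surface measure on $\partial D$ divided by $|\bn|$. The divergence theorem gives
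\begin{equation}\label{eq:div}\int_{\partial D}\bn\otimes y\dd\mathfrak m=|D|\,\mathrm I.\end{equation}

Choose a linear map $T_x:\be^\perp\to\R^d$ such that $T_xD_x$ has the same matrix of second moments $\int y\otimes y\dd y=c_d\mathrm I$ as the unit ball. It is unique up to an orthogonal map. Let $\rho=\rho(x,\omega)$, $\omega\in\Sph^{d-1}$, be the radial function of $T_xD_x$, and put $f:=-\log\rho$. By Lemma~\ref{lem:W}, locally on $S$ we may choose $T_x$ to be Lipschitz, and then $f$ is Lipschitz in $(x,\omega)$. The operators $\nabla$ and $\Delta$, applied to $f$, act in the variable $\omega$.

\begin{definition}
The \emph{energy} at $x\in S$ is $\cE(x):=\int_{\Sph^{d-1}}|\nabla f|^2\dd\omega$.
\end{definition}

\noindent The energy vanishes if and only if $D_x$ is an ellipsoid, and then $f=0$. When convex bodies converge, their normals converge almost everywhere, and they converge uniformly if the limit is a ball. Therefore $\cE$ is continuous, and by compactness
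\begin{equation}\label{eq:small}\|f\|_\infty+\|\nabla f\|_\infty\to0\quad\text{as}\quad\cE(x)\to0.\end{equation}
Finally, $\exp f$ is the restriction of a norm, so $\Delta f\geq-C$ in the sense of distributions. Since $\Delta f$ has total integral zero, it is a measure of total variation at most $C$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Infinitesimal properties of symmetric supporting cones}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We call an open subset $S_0\subseteq S$ \emph{admissible} if the tangent hyperplanes at its points stay at distance at least $c$ from $K$. A convex hypersurface $S$ is itself admissible. Throughout this section we fix an admissible set $S_0$.

We work in a local Lipschitz graph parametrization of $S$. A point $x\in S_0$ is \emph{regular} if the parametrization, $\be$, and $T$ are differentiable at $x$, and $f$ is differentiable at $(x,\omega)$ for almost every $\omega$. By the theorems of Rademacher and Fubini, almost every point is regular. At such a point, write the unit normal of $S$ that belongs to $N_x$ as
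$$p+\varrho\be,\qquad p\perp\be,\quad\varrho=\sqrt{1-|p|^2}\geq c.$$
Thus $p=0$ precisely at the critical points of $W|_S$. Admissibility means that $g_x(p+\varrho\be)\geq c$, whence
\begin{equation}\label{eq:inside}p\in\vartheta D_x\quad\text{for a constant }\vartheta<1.\end{equation}

\subsection{First variation of the silhouette}

Fix a regular point $x$. For $x'\in S$ near $x$, identify $\be(x')^\perp$ with $\be(x)^\perp$ by the shortest rotation. Let $y=y(x',\omega)$ be the point of $\partial D_{x'}$ in the direction $\omega$. For a vector $\xi$ tangent to $S$ at $x$, the \emph{velocity} of the silhouette is the function $v_\xi:=\langle\bn,\partial_\xi y\rangle$, defined almost everywhere on $\partial D_x$. It is the derivative of the logarithm of the radial function.

A function on $\partial D_x$ is \emph{trivial} if it equals $\langle\bn,My\rangle$ for some linear map $M$, i.e., if it is the velocity of a linear deformation. Studying such velocities modulo trivial ones is in the spirit of the work of S.~Ivanov, D.~Mamaev, and A.~Nordskova \cite{IMN} on Banach's problem.

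\begin{lemma}\label{lem:variation}
Let $x$ be a regular point. There are functions $s,r$ on $\partial D_x$ and a linear map $J$ of $\be^\perp$, with $c\leq s\leq C$, $|r|\leq C$, and $\|J\|\leq C$, such that
\begin{equation}\label{eq:constraint}s(y)\,y-r(y)\,p=J^\top\bn(y)\quad\text{almost everywhere.}\end{equation}
If $p\neq0$ and $q$ is any quadratic form with $q(p)=1$, then for every tangent vector $\xi$
\begin{equation}\label{eq:velocity}v_\xi=\langle\xi,\be\rangle\,(1-q)\,s+\text{a trivial function}.\end{equation}
\end{lemma}

\begin{proof}
Put $u:=\sqrt{1-|y|^2}$, so that $\nu:=y+u\be\in\partial N_x$, and let $z\in K\cap H_\nu$. The function
$$(x',\omega')\mapsto\langle x'-z,\nu(x',\omega')\rangle=h(\nu(x',\omega'))-\langle z,\nu(x',\omega')\rangle$$
is non-negative and vanishes at $(x,\omega)$. So its differential vanishes there, for almost every $\omega$.

For $w\in\be^\perp$, let $\tilde w:=w-u^{-1}\langle y,w\rangle\be$ be the lift of $w$ to the tangent space of the sphere at $\nu$. Varying $\omega$, we see that the functional $w\mapsto\langle x-z,\tilde w\rangle$ vanishes on the tangent space of $\partial D_x$. Since $\tilde y=\nu-u^{-1}\be$, it follows that
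$$\langle x-z,\tilde w\rangle=-\frac{\langle\bn,w\rangle}{u\sigma},\qquad\text{where}\quad\sigma(y):=\frac1{\langle x-z,\be\rangle}.$$
Note that $c\leq\sigma\leq C$, because $\langle x-z,\be\rangle\geq g_x(\be)$. Next, $\partial_\xi\nu$ is the lift of $\partial_\xi y+u\,\partial_\xi\be$. Hence, varying $x$, we get
\begin{equation}\label{eq:raw}v_\xi=u\sigma\langle\xi,\nu\rangle-u\langle\bn,\partial_\xi\be\rangle.\end{equation}

Tangent vectors have the form $\xi=\eta+\xi_0\be$, where $\eta\in\be^\perp$ is arbitrary and $\xi_0=-\langle\eta,p\rangle/\varrho$. Define $J\eta:=\partial_\xi\be$, and write $\sigma=s+\varrho r/u$ with $s$ even and $r$ odd. All the silhouettes are origin-symmetric, so $v_\xi$ is even. Therefore the odd and even parts of \eqref{eq:raw} read
$$\langle\eta,y\rangle s-\langle\eta,p\rangle r=\langle\bn,J\eta\rangle,\qquad v_\xi=\xi_0(1-|y|^2)s+\varrho\langle\eta,y\rangle r.$$
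The first identity is \eqref{eq:constraint}.

Let $p\neq0$. For $\eta\perp p$ we have $\langle\eta,y\rangle s=\langle\bn,J\eta\rangle$. Multiplying by linear forms and summing, we find that $q_0s$ is trivial for every quadratic form $q_0$ with $q_0(p)=0$. Moreover, $|p|^2r=\langle p,y\rangle s-\langle\bn,Jp\rangle$. Thus, up to a trivial function,
$$v_\xi=\Big(\xi_0-\xi_0|y|^2+\varrho\frac{\langle\eta,y\rangle\langle p,y\rangle}{|p|^2}\Big)s.$$
At $y=p$, the quadratic part of the bracket equals $-\xi_0(|p|^2+\varrho^2)=-\xi_0$. So it may be replaced by $-\xi_0q$.
\end{proof}

\subsection{Constraints resulting from the symmetry}

We first consider points where $p$ is small. The case $p\equiv0$ is the one that occurs for caustics \cite{Berger,Gruber}.

\begin{lemma}\label{lem:critical}
For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that $|p|\geq c_\varepsilon$ at all regular points where $\cE\geq\varepsilon$.
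\end{lemma}

\begin{proof}
Otherwise, there are regular points $x_j\to x\in S$ with $p_j\to0$, $J_j\to J$, and $\cE(x)\geq\varepsilon$. Passing to the limit in \eqref{eq:constraint}, at every smooth point $y\in\partial D_x$ we get $J^\top\bn=s(y)y$ with $s(y)\geq c$. By \eqref{eq:div}, $|D_x|J^\top=\int s\,y\otimes y\dd\mathfrak m$, so $J$ is symmetric and positive definite. The gradient of the form $\langle J^{-1}y,y\rangle$ is then normal to $\partial D_x$ almost everywhere, so this form is constant on $\partial D_x$. Hence $\cE(x)=0$, a contradiction.
\end{proof}

Now let $x$ be a regular point with $p\neq0$. For the rest of this section, we transport everything to $\R^d$ by $T_x$. We write $D$ for $T_xD_x$ and keep the letters $p,y,\bn,s$. Let $\theta\in(0,\pi)$ be the angle between $\omega$ and $p$. If $d=2$, we take instead the oriented angle modulo $\pi$. We refer to $\pm p/|p|$ as the \emph{poles}.

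\begin{lemma}\label{lem:structure}
The function $f(x,\cdot)$ depends only on $\theta$. With $\beta:=\mathrm df/\mathrm d\theta$, there are numbers $s_0>0$ and $\alpha$ such that
\begin{equation}\label{eq:s}s=s_0\rho^{-2}\Phi,\qquad\Phi:=1+\alpha\beta+(\beta-\alpha)\cot\theta.\end{equation}
Moreover, $\beta-\alpha=O(\sin\theta)$, and $\alpha=0$ if $d\geq3$.
\end{lemma}

\begin{proof}
By \eqref{eq:constraint}, for each linear form $\ell$ with $\ell(p)=0$ there is a vector $a_\ell$, linear in $\ell$, such that $\ell s=\langle\bn,a_\ell\rangle$. By \eqref{eq:div},
$$|D|\,\ell'(a_\ell)=\int_{\partial D}\ell\ell's\dd\mathfrak m,$$
so $\ell'(a_\ell)$ is an inner product on the space of these forms. Choose an orthonormal basis $y_1,\ldots,y_{d-1}$ of this space, and complete it by a form $y_d$ vanishing on all the $a_\ell$. In these coordinates, the norm of $D$ satisfies $\partial_i\|y\|_D=sy_i$ almost everywhere on $\partial D$, for $i<d$. Hence it is annihilated by the fields $y_j\partial_i-y_i\partial_j$ with $i,j<d$.

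If $d\geq3$, then $D$ is invariant under the resulting group $\mathrm{SO}(d-1)$, which fixes $p$ and acts irreducibly on $\{y_d=0\}$. By our normalization, linear symmetries of $D$ are orthogonal. So $D$ is a Euclidean body of revolution about $p$, and $a_\ell=s_0\nabla\ell$ for some $s_0>0$. If $d=2$, then $f$ depends only on $\theta$ because it is even.

In both cases, consider a plane through $p$, with orthonormal coordinates in which $\omega=(\sin\theta,\cos\theta)$. For the first coordinate $\ell$ we have $a_\ell=s_0(1,-\alpha)$, where $s_0>0$, and $\alpha=0$ if $d\geq3$. Substituting
$$\ell(y)=\rho\sin\theta,\qquad\bn=\rho^{-1}(\sin\theta+\beta\cos\theta,\ \cos\theta-\beta\sin\theta)$$
into $\ell s=\langle\bn,a_\ell\rangle$ gives \eqref{eq:s}. The bound on $\beta-\alpha$ follows from the boundedness of $s$.
\end{proof}

In particular, $|\alpha|\leq\|\nabla f\|_\infty$. Put
$$\tau:=|p|^{-2},\qquad\kappa:=\tau-\rho^{-2}.$$
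A change of the frame $T_x$ contributes only a trivial function to the velocity. So \eqref{eq:velocity} with $q(y)=\tau|y|^2$ becomes
\begin{equation}\label{eq:evolution}\partial_\xi f=s_0\langle\xi,\be\rangle\,\kappa\Phi+L_M,\qquad L_M:=\langle\bn,My\rangle=\langle\omega+\nabla f,M\omega\rangle,\end{equation}
for some matrix $M$ depending on $x$ and $\xi$.

\subsection{Monotonicity of the energy}

Equation \eqref{eq:evolution} is a transport equation with a singular coefficient. The key point is that \eqref{eq:inside} makes it dissipative.

\begin{lemma}\label{lem:monotone}
The energy is locally Lipschitz on $S$. There is $\delta>0$ such that at almost every $x\in S_0$ with $0<\cE(x)<\delta$ we have
$$\partial_\xi\cE=-b(x)\langle\xi,\be\rangle\quad\text{for all tangent vectors }\xi,\qquad\text{where }b(x)\geq0.$$
\end{lemma}

\begin{proof}
\emph{Step 1: regularization.} Since $D$ may have corners, we use a commutator argument as in \cite{DL}. For a function $\varphi$ on $\Sph^{d-1}$, let $\varphi_\varepsilon$ be the average of $\varphi\circ O$ with respect to a smooth probability density on the rotations $O$ that are $\varepsilon$-close to the identity. At regular points, the function $\cE_\varepsilon:=\int|\nabla f_\varepsilon|^2$ satisfies
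$$\partial_\xi\cE_\varepsilon=-2\int(\partial_\xi f)_\varepsilon\,\Delta f_\varepsilon.$$
Since $f$ is Lipschitz in $x$ and $\|\Delta f_\varepsilon\|_1\leq C$, the functions $\cE_\varepsilon$ are locally uniformly Lipschitz on $S$. They converge to $\cE$, which proves the first assertion. Define
$$\cI(\varphi):=\lim_{\varepsilon\to0}\Big(-2\int\varphi_\varepsilon\,\Delta f_\varepsilon\Big)$$
whenever the limit exists. At regular points with $\cE>0$ we have $p\neq0$ by Lemma~\ref{lem:critical}, and we will see that $\cI$ exists for both terms of \eqref{eq:evolution}. By dominated convergence, it follows that $\partial_\xi\cE=\cI(\partial_\xi f)$ almost everywhere on the open set $S_0\cap\{\cE>0\}$.

Let $\varphi=A+\langle X,\nabla f\rangle$, where $A$ is a Lipschitz function and $X$ is a Lipschitz vector field. Then $\varphi_\varepsilon-A-\langle X,\nabla f_\varepsilon\rangle\to0$ uniformly, because $\nabla f$ is bounded and $|X(O\omega)-OX(\omega)|=O(\varepsilon)$. We may thus integrate by parts with the smooth function $f_\varepsilon$ and pass to the limit, which gives
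\begin{equation}\label{eq:chain}\cI(\varphi)=\int\Big(2\langle\nabla A,\nabla f\rangle+2\langle\nabla_{\nabla f}X,\nabla f\rangle-|\nabla f|^2\Div X\Big)\dd\omega.\end{equation}
In particular, $\cI(L_M)$ exists.

\emph{Step 2: the main term.} We have $\kappa\Phi=A+B\beta$, with $A:=\kappa(1-\alpha\cot\theta)$ and $B:=\kappa(\alpha+\cot\theta)$. Let $\chi(\theta)$ be a cutoff that vanishes near $0$ and $\pi$, and passes monotonically to the value $1$ within distance $t$ of each endpoint. The measure $\Delta f$ has no atoms at the poles: for $d\geq3$ because $\nabla f$ is bounded, and for $d=2$ because $\beta$ tends to $\alpha$ from both sides. As $\kappa\Phi$ is bounded, the contribution of $(1-\chi)\kappa\Phi$ to the upper and lower limits defining $\cI$ tends to zero with $t$. By \eqref{eq:chain},
$$\cI(\chi\kappa\Phi)=\int\chi\big(2A'\beta+B'\beta^2-(d-2)B\beta^2\cot\theta+\alpha^2(\kappa\cot\theta)'\big)\dd\omega+\int\chi'\kappa\,\Xi\dd\omega,$$
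where
$$\Xi:=2\beta+\alpha\beta^2+(\beta-\alpha)^2\cot\theta.$$
Here we have added $\alpha^2\int(\chi\kappa\cot\theta)'\dd\omega$, which vanishes because either $\alpha=0$ or $d=2$. The last integral tends to zero with $t$. Indeed, $\kappa\Xi$ has the same limit at $0$ and at $\pi$, and this limit is zero if $d\geq3$. Since $\kappa'=-2\beta\rho^{-2}$, we arrive at
\begin{equation}\label{eq:main}\cI(\kappa\Phi)=-\int\Big(\kappa\frac{(\beta-\alpha)^2}{\sin^2\theta}+(d-2)\kappa\beta^2\cot^2\theta+2\rho^{-2}\beta\,\Xi\Big)\dd\omega.\end{equation}

Put
$$\cD:=\int\frac{(\beta-\alpha)^2}{\sin^2\theta}\dd\omega.$$
Then $\cD\geq\cE$, since either $\alpha=0$ or $\int\beta=0$. From now on, let $\cE<\delta$ with $\delta$ small. By \eqref{eq:small} and \eqref{eq:inside}, we have $\tau\geq1$, $\kappa\geq\frac12(1-\vartheta^2)\tau$, and $2\beta^2+\alpha\beta^3\geq0$. The remaining part of $2\rho^{-2}\beta\,\Xi$ contributes at most $C\|\nabla f\|_\infty\cD$ to \eqref{eq:main}. Hence, for small $\delta$,
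\begin{equation}\label{eq:dissipation}\cI(\kappa\Phi)\leq-c\tau\cD.\end{equation}

\emph{Step 3: the trivial term.} By \eqref{eq:chain}, $\cI(L_M)=0$ if $M$ is scalar or skew-symmetric. So $\cI(L_M)$ depends only on the traceless symmetric part $M_0$ of $M$. The function $A_0:=\langle\omega,M_0\omega\rangle$ is a spherical harmonic of degree $2$, and our normalization gives $\int A_0\rho^{d+2}=0$. Expand $\rho^{d+2}=\exp(-(d+2)f)$ about the mean value $\bar f$ of $f$. By the Poincar\'e inequality,
$$\Big|\int\langle\nabla A_0,\nabla f\rangle\Big|=2d\,\Big|\int A_0f\Big|\leq C\|M_0\|\int(f-\bar f)^2\leq C\|M_0\|\cE.$$
Together with \eqref{eq:chain}, this yields $|\cI(L_M)|\leq C\|M_0\|\cE$.

It remains to find $M_0$. Differentiating the normalization, and using the divergence theorem, we get
$$\int\omega\otimes\omega\,\rho^{d+2}\,\partial_\xi f\dd\omega=0,\qquad\int\omega\otimes\omega\,\rho^{d+2}L_M\dd\omega=c_d\big(M+M^\top+(\tr M)\mathrm I\big).$$
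So by \eqref{eq:evolution}, $M_0=s_0\langle\xi,\be\rangle M_1$, where $-2c_dM_1$ is the traceless part of $\int\omega\otimes\omega\,\rho^{d+2}\kappa\Phi\dd\omega$. The distance in $L^1$ from $\rho^{d+2}\kappa\Phi$ to the constants is at most
$$C\tau\big(\|f-\bar f\|_1+\|\Phi-1\|_1\big)\leq C\tau\cD^{1/2}.$$
Therefore $\|M_1\|\leq C\tau\cD^{1/2}$, and $|\cI(L_{M_1})|\leq C\tau\cD^{1/2}\cE\leq C\delta^{1/2}\tau\cD$. By \eqref{eq:dissipation}, the lemma holds with
$$b:=-s_0\big(\cI(\kappa\Phi)+\cI(L_{M_1})\big)\geq s_0(c-C\delta^{1/2})\tau\cD\geq0.\qedhere$$
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{lemma}\label{lem:maximum}
If $S_0=S\cap\{W<\lambda\}$ is admissible, then $\cE=0$ on $S_0$.
\end{lemma}

\begin{proof}
Suppose that $\cE(x_1)>0$ for some $x_1\in S_0$. Let $x_0$ be a maximum point of
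$$\Psi:=\min\{\cE,\delta\}-\varepsilon W$$
on the compact set $S\cap\{W\leq W(x_1)\}$, where $\varepsilon>0$ is so small that $\cE(x_0)>0$. The differential of $\min\{\cE,\delta\}$ vanishes almost everywhere on $\{\cE\geq\delta\}$. So by Lemma~\ref{lem:monotone}, almost everywhere near $x_0$,
\begin{equation}\label{eq:descent}\partial_\xi\Psi\geq-\varepsilon\,\partial_\xi W>0\quad\text{whenever}\quad\langle\xi,\be\rangle<0.\end{equation}

Near $x_0$, write $S$ as the graph $x_0+w+\psi(w)\be(x_0)$, $w\perp\be(x_0)$, where $\psi$ is concave or of class $C^1$. By Lemma~\ref{lem:critical}, $|\nabla\psi|$ is bounded away from zero almost everywhere near $0$. Hence $\psi$ has a non-zero supergradient, respectively gradient, $\gamma$ at $0$.

For small $t_0$, we have $\langle\nabla\psi,\gamma\rangle\geq|\gamma|^2/2$ almost everywhere in a neighborhood of the segment $\{-t\gamma:0<t<t_0\}$. In the $C^1$ case this follows from continuity. In the concave case it follows from the monotonicity and upper semicontinuity of the superdifferential. After decreasing $t_0$ and the neighborhood, the tangent vectors $\xi=-\gamma-\langle\nabla\psi,\gamma\rangle\be(x_0)$ satisfy $\langle\xi,\be\rangle\leq-|\gamma|^2/4$ there. Integrate \eqref{eq:descent} along almost every parallel segment and pass to the limit. We find that $W$ strictly decreases and $\Psi$ strictly increases along the curve $w=-t\gamma$. This contradicts the choice of $x_0$.
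\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
The whole of $S$ is admissible, so $\cE\equiv0$ by Lemma~\ref{lem:maximum}. Thus every cone $C_x$, $x\in S$, is ellipsoidal, and Theorem~\ref{thm:BG} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-convex hypersurfaces}\label{sec:general}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we work under the assumptions of Theorem~\ref{thm:general}. Let $\Omega$ and $\Omega'$ be the bounded and the unbounded component of $\R^n\setminus S$. Place the origin in $\Int K$. The map $\nu\mapsto\nu^\circ:=\nu/h(\nu)$ identifies $\Sph^{n-1}$ with the boundary of the polar body $K^\circ$. It carries $\partial N_x\cap\Sph^{n-1}$ onto the section
$$E_x:=\partial K^\circ\cap x^\circ,\qquad x^\circ:=\{w:\langle x,w\rangle=1\}.$$
If $n=3$, then $K^\circ$ is strictly convex by assumption.

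\subsection{A quadratic patch}

\begin{lemma}\label{lem:seed}
Some non-empty open subset of $\partial K^\circ$ is contained in a quadric.
\end{lemma}

\begin{proof}
At a minimum point of $W|_S$, the tangent hyperplane is orthogonal to $\be\in\Int N_x$, so it misses $K$. By compactness, $S_0=S\cap\{W<\lambda\}$ is admissible for some $\lambda>\min_SW$. By Lemma~\ref{lem:maximum}, for $x\in S_0$ the section $E_x$ is an ellipsoid, say the zero set of a quadratic polynomial $q_x$ on $x^\circ$.

Choose affinely independent points $x_1,x_2,x_3\in S_0$ whose plane misses $K$, and put $\ell_i:=\langle x_i,\cdot\rangle-1$. For $x\in S_0$ near $x_3$, the hyperplanes $x_1^\circ,x_2^\circ,x^\circ$ have a common point in $\Int K^\circ$. On the intersection of any two of them, the corresponding polynomials define the same ellipsoid (a pair of points if $n=3$), so they are proportional. Hence there is a quadratic polynomial $q$ on $\R^n$ that restricts to non-zero multiples of $q_{x_1}$ and $q_{x_2}$. Rescale $q_x$ to agree with $q$ at the common point. Then $q-q_x$ vanishes on $x^\circ\cap x_1^\circ$ and on $x^\circ\cap x_2^\circ$, so it equals $a(x)\ell_1\ell_2$ on $x^\circ$ for some number $a(x)$. In other words, $q-a(x)\ell_1\ell_2$ vanishes on $E_x$.

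Pick $\nu^\circ\in E_{x_3}\setminus(x_1^\circ\cup x_2^\circ)$. By admissibility, $S_0$ is transversal to $H_\nu$, and there is $x_4\in S_0\cap H_\nu$ near $x_3$, $x_4\neq x_3$, such that the line $x_3x_4$ misses $K$. Then $x_4^\circ$ cuts $E_{x_3}$ transversally at $\nu^\circ$. So for $x$ near $x_4$, the section $E_x$ meets $E_{x_3}$ near $\nu^\circ$, whence $a(x)=a(x_3)$. By transversality of $S_0$ and $H_\nu$, these sections cover a neighborhood of $\nu^\circ$ in $\partial K^\circ$.
\end{proof}

\subsection{Propagation of algebraicity}

\begin{definition}
Let $\cA\subseteq\Sph^{n-1}$ be the union of all open sets $V$ such that some non-zero polynomial vanishes on $\{\nu^\circ:\nu\in V\}$, and $h$ is real-analytic on $V$ outside a real algebraic set of dimension at most $n-3$. Let $\cA^*\subseteq\cA$ be the subset where $h$ is real-analytic.
\end{definition}

\noindent Both sets are open, and they are non-empty by Lemma~\ref{lem:seed}. A set of codimension two does not separate a manifold, so $\cA^*$ meets each component of $\cA$ in a connected dense subset. The next lemma adapts the degree reduction argument of incidence geometry (cf. \cite{GK}).

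\begin{lemma}\label{lem:polynomial}
Let $x_0\in S\cap H_\mu$ and $R_{x_0}\mu\in\cA^*$. Then there are a neighborhood $V$ of $\mu$ in $\Sph^{n-1}$ and a non-zero polynomial $F$ such that, for all $x\in S$ near $x_0$, the set $\partial N_x\cap V$ is a real-analytic hypersurface on which $F(\nu^\circ)=0$.
\end{lemma}

\begin{proof}
Near $R_{x_0}\mu$, the function $g_{x_0}$ is analytic, with gradient $x_0-\nabla h\neq0$. So for $x$ near $x_0$, the cone $\partial N_x$ meets a fixed small box about $R_{x_0}\mu$ in a connected analytic hypersurface $Y_x$ of the sphere. The corresponding piece of $\partial K^\circ$ lies in an irreducible algebraic hypersurface, say of degree $k$, which is different from $x^\circ$. Hence $Y_x$ lies in an algebraic cone of degree at most $k$.

For $x\in S$, the same is true of $X_x:=R_xY_x$. This is an open piece of $\partial N_x\cap\Sph^{n-1}$, it contains $\partial N_x\cap V$ for a fixed neighborhood $V$ of $\mu$, and it depends continuously on $x$ in the $C^1$ topology. Let $Z_x$ be the complex Zariski closure of its image in $E_x$. Since $X_x$ is connected and analytic, $Z_x$ is an irreducible hypersurface of $x^\circ$, of degree at most $k$.

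We claim that for every $\mu'$ in a dense open subset of $X_{x_0}$, there are points $x'\in S$ arbitrarily close to $x_0$ such that $X_{x'}$ meets $X_{x_0}$ transversally at $\mu'$. Let $z\in K\cap H_{\mu'}$. By \eqref{eq:normal}, it is enough to find $x'\in S\cap H_{\mu'}$ off the line $x_0z$. This is possible unless $T_{x_0}S=H_{\mu'}$, or $n=3$ and $T_{x_0}S$ contains the line $x_0z$. In the latter case, the great circle tangent to $X_{x_0}$ at $\mu'$ passes through the normal of $S$. This cannot happen along an arc, because $K^\circ$ is strictly convex. The claim follows.

Take $m$ so large that
$$\binom{m+n}{n}>(km+1)\,k\binom{m+n-2}{n-2}.$$
Choose successively $km+1$ pairs $(\mu_j,x_j)$ as in the claim, with $\langle x_i-x_0,\mu_j\rangle\neq0$ for $i<j$. This is possible because $(x_i-x_0)^\perp$ is transversal to $X_{x_0}$ at $\mu_i$, and so meets it in a nowhere dense set. The restrictions to $Z_{x_j}$ of polynomials of degree at most $m$ form a space of dimension at most $k\binom{m+n-2}{n-2}$. Hence some non-zero real polynomial $F$ of degree at most $m$ vanishes on all the $Z_{x_j}$.

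For $x\in S$ close enough to $x_0$, the hypersurface $X_x$ still meets each $X_{x_j}$ transversally, at a point whose image lies on no $x_i^\circ$ with $i<j$. Thus $Z_x\cap\{F=0\}$ contains $km+1$ distinct irreducible varieties of dimension at least $n-3$. By B\'ezout's theorem, $F$ vanishes on $Z_x$.
\end{proof}

\begin{lemma}\label{lem:crossing}
Let $\Gamma\subseteq S\cap H_\mu$ be a compact connected set such that $R_x\mu\in\cA^*$ for all $x\in\Gamma$. Suppose that every neighborhood of $\Gamma$ in $S$ has points strictly on both sides of $H_\mu$. Then $\mu\in\cA$.
\end{lemma}

\begin{proof}
Cover $\Gamma$ by finitely many neighborhoods from Lemma~\ref{lem:polynomial} and multiply the polynomials. The conclusion of that lemma then holds, with a single pair $V,F$, for all $x$ in a connected open neighborhood $S'$ of $\Gamma$ in $S$. After shrinking $V$, the set $S'$ has points on both sides of $H_\nu$ for every $\nu\in V$. In particular, it meets $H_\nu$, so $F(\nu^\circ)=0$ on $V$.

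It remains to bound the singular set of $h$. Identify $V$ with its central projection to the hyperplane $\mu+\mu^\perp$. There $h$ is a continuous root of a square-free polynomial with polynomial coefficients. Let $P$ be the square-free part of the product of its discriminant and its leading coefficient. Then $h$ is analytic where $P\neq0$, and the set $\{P=0,\ \nabla P=0\}$ has dimension at most $n-3$.

Suppose that $h$ fails to be analytic at some other point. Near this point, $\Lambda:=\{P=0\}$ is an analytic hypersurface, and we may use analytic coordinates $(w,P)$ with $w\in\Lambda$. By the Puiseux theorem with parameters, on the two sides of $\Lambda$ the function $h$ has convergent expansions in fractional powers of $|P|$, with coefficients analytic in $w$. Let $\gamma$ be the first exponent at which they fail to match a single power series. Then
$$h=h_0+a_\pm(w)|P|^\gamma+o(|P|^\gamma),$$
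where $h_0$ is analytic. After replacing $\Lambda$ by a non-empty open subset, the middle term is not an analytic function of $P$ for any $w\in\Lambda$. So $h$ is not analytic along any analytic curve transversal to $\Lambda$. But $h$ agrees with a linear function on $\partial N_x$. Consequently,
\begin{equation}\label{eq:tangent}\text{for }x\in S',\ \partial N_x\text{ is tangent to }\Lambda\text{ at each of their common points.}\end{equation}
By \eqref{eq:normal}, for $w\in\Lambda$ the set $S'\cap H_w$ is therefore contained in a line. It also separates $S'$, which is impossible if $n\geq4$.

Let $n=3$. Parametrize $\Lambda$ analytically by $w(t)$ and put $G_x(t):=g_x(w(t))$. This function is analytic in $t$ and affine in $x$. By \eqref{eq:tangent}, it has no simple zeros when $x\in S'$. Since $\partial K^\circ$ contains no segment, there is $t_0$ for which $G_x(t_0),G_x'(t_0),G_x''(t_0)$ are linearly independent affine functions of $x$. They have at most one common zero. At any other point $x\in S'\cap H_{w(t_0)}$, we have $G_x''(t_0)\neq0$. Then $G_{x'}(t_0)G_x''(t_0)\geq0$ for all nearby $x'\in S'$, since otherwise $G_{x'}$ would have a simple zero. So near $x$, the surface $S'$ lies on one side of $H_{w(t_0)}$.

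Consider the two parts of $S'$ lying strictly on either side of $H_{w(t_0)}$. We have shown that their closures cover $S'$ and share at most one point. This is impossible, since a point does not separate a connected surface.
\end{proof}

\subsection{Pairs of supporting hyperplanes}

For unit vectors $\nu\neq\pm\mu$, minimize $W$ on the flat $H_\nu\cap H_\mu$. Either all the minimizers lie in $K$, or by Lemma~\ref{lem:W} there is a unique minimizer $x(\nu,\mu)\notin K$, which depends continuously on the pair. If $x=x(\nu,\mu)\in S$, then $\be(x)$ lies in the plane spanned by $\nu,\mu\in\partial N_x$, so $\nu=R_x\mu$. Conversely, every $x\in S\cap H_\mu$ equals $x(R_x\mu,\mu)$.

Let $O\subset\Sph^{n-1}\times\Sph^{n-1}$ consist of the diagonal and the pairs whose minimizers lie in $\Omega$. Let $O'$ consist of the pairs $(\nu,-\nu)$ and the pairs whose minimizer lies in $\Omega'$. As $|\nu-\mu|\to0$, the distance from $H_\nu\cap H_\mu$ to $K$ tends to zero, as one sees by projecting onto the plane spanned by $\nu,\mu$. As $|\nu+\mu|\to0$, this distance tends to infinity. Hence $O$ and $O'$ are disjoint open sets.

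\begin{lemma}\label{lem:sides}
Let $\cA_0\neq\Sph^{n-1}$ be a component of $\cA$. Let $U$ and $U'$ be the open sets of those $\mu$ for which $\cA_0\times\{\mu\}$ meets $O$ and $O'$, respectively. Then $U\cap U'\subseteq\cA$ and $U\cup U'=\Sph^{n-1}$.
\end{lemma}

\begin{proof}
Let $\mu\in U\cap U'$. There is a path $\nu(t)$ in $\cA_0\cap\cA^*$ such that $(\nu(t),\mu)$ starts in $O$ and ends in $O'$. Let $t_1$ be the infimum of the times spent in $O'$, and let $t_0$ be the supremum of the earlier times spent in $O$. Then $\Gamma:=\{x(\nu(t),\mu):t_0\leq t\leq t_1\}$ is contained in $S\cap H_\mu$. There are arbitrarily small extensions of this path in $H_\mu$ that join $\Omega$ to $\Omega'$. Their small translates by $\pm\varepsilon\mu$ still do so, and hence meet $S$ near $\Gamma$. Lemma~\ref{lem:crossing} gives $\mu\in\cA$.

Now suppose that $\mu_0\notin U\cup U'$. Then $\nu\mapsto x(\nu,\mu_0)$ is a continuous injection of $\overline{\cA_0}$ into $S\cap H_{\mu_0}$. By invariance of domain, the image $\Pi$ of $\cA_0$ is a bounded open subset of $H_{\mu_0}$. Choose a closed ball $\Pi_1$ of $H_{\mu_0}$ inside the image of $\cA_0\cap\cA^*$. For every $x\in\Pi_1$ the cone $N_x$ is smooth at $\mu_0$, so by \eqref{eq:normal} the face $K\cap H_{\mu_0}$ is a single point $z$. Extend the segment from $z$ to the center of $\Pi_1$ until it reaches a point $x_*$ of the relative boundary of $\Pi$. Then $x_*=x(\nu_*,\mu_0)$ for some $\nu_*\in\partial\cA_0$. We will show that $\nu_*\in\cA$, which is a contradiction.

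Since $T_{x_*}S=H_{\mu_0}$, the hypersurface $S$ is transversal to $H_{\nu_*}$ near $x_*$. Let $x\to x_*$ in $S\cap H_{\nu_*}$, with $x\neq x_*$, and put $\mu:=R_x\nu_*$. Then $\mu\to\mu_0$ and $\mu\neq\mu_0$. As $\be(x)$ is the unit vector along $\nu_*+\mu$, we have
$$|\be(x)-\be(x_*)|\leq C|\mu-\mu_0|,\qquad\langle x-x_*,\mu_0\rangle=o(|x-x_*|),\qquad\langle x-x_*,\be(x_*)\rangle=o(|x-x_*|).$$
Lemma~\ref{lem:W} now gives $c|x-x_*|^2\leq C|\mu-\mu_0||x-x_*|+o(|x-x_*|^2)$. Hence $|x-x_*|=O(|\mu-\mu_0|)$, and the distance from $x_*$ to $H_\mu$ is $|\langle x-x_*,\mu\rangle|=o(|\mu-\mu_0|)$. It follows that the flat $H_\mu\cap H_{\mu_0}$ passes within $o(1)$ of $x_*$. It also passes within $o(1)$ of $K$, and thus of $z$. So for $x$ close to $x_*$ it meets the interior of $\Pi_1$.

At such a point $x'$, the hyperplane $H_\mu$ is transversal to $S$, and $R_{x'}\mu\in\cA^*$. By Lemma~\ref{lem:crossing}, $\mu\in\cA$. The map $x\mapsto\mu$ is a continuous injection of a manifold of dimension $n-2$, so we may choose $x$ with $\mu\in\cA^*$. Applying Lemma~\ref{lem:crossing} to $\nu_*$ and $\Gamma=\{x\}$, we get $\nu_*\in\cA$.
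\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
It is enough to show that $\cB:=\Sph^{n-1}\setminus\cA$ is empty. Indeed, $\cA^*$ is then connected and dense, so the quadratic equation from Lemma~\ref{lem:seed} holds on all of $\partial K^\circ$. Hence $K^\circ$ and $K$ are ellipsoids.

Suppose that $\cB\neq\emptyset$. We claim that no component $Y$ of $\cA$ or of $\cB$ contains a pair of antipodal points. Let us first check that
\begin{equation}\label{eq:antipodal}\partial Y\cap(-\overline Y)=\emptyset.\end{equation}
By compactness, there is $\eta>0$ such that, for every component $\cA_0$ of $\cA$, the sets $U$ and $U'$ from Lemma~\ref{lem:sides} contain the $\eta$-neighborhoods of $\cA_0$ and $-\cA_0$, respectively. If $Y=\cA_0$, then $\partial Y\subseteq U\setminus\cA$ is disjoint from $U'\supseteq-\overline Y$. If $Y$ is a component of $\cB$ and $\mu\in\partial Y$, choose $\cA_0$ at distance less than $\eta$ from $\mu$. Then $\mu\in U$ and $-\mu\in U'$. The sets $U,U'$ partition $\cB$ and $Y$ is connected, so $Y\subseteq U\setminus U'$ and $-\mu\notin Y$. This proves \eqref{eq:antipodal}.

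By \eqref{eq:antipodal}, the connected set $-\overline Y$ is either disjoint from $Y$ or contained in $\Int Y$. In the second case $\overline Y\subseteq-\Int Y\subseteq\Int Y$, so $Y$ would be the whole sphere. The claim follows.

For small $\varepsilon$, no component of the $\varepsilon$-neighborhood $\cB_\varepsilon$ of $\cB$ contains antipodal points either, because a Hausdorff limit of continua is connected. Choose a compact region with smooth boundary that lies in $\cB_\varepsilon$ and contains $\cB$ in its interior. Its boundary cuts the sphere into finitely many pieces. Each component of the boundary separates the sphere, so the adjacency graph of the pieces is a tree. Map a thin collar of each boundary component onto the corresponding edge, and the rest of each piece to the corresponding vertex. We obtain a continuous map from $\Sph^{n-1}$ to a tree, each of whose fibers is a connected subset of $\cA$ or of $\cB_\varepsilon$. A finite tree embeds in $\R^2$ and $n-1\geq2$. So by the Borsuk--Ulam theorem, some fiber contains antipodal points, a contradiction.
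\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Affinely symmetric supporting cones}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A convex body has at most one center of symmetry, but it may have many projective centers. We obtain such a body from the classical construction of Schottky groups.

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Regard the interior of the closed unit ball $B$ as the Klein model of hyperbolic space. Let $u_0,\ldots,u_n$ be the vertices of a regular simplex inscribed in $B$. Take $t<1$ so close to $1$ that the $2n+2$ caps $\pm B_i$, where $B_i:=\{x\in B:\langle x,u_i\rangle\geq t\}$, are pairwise disjoint. The hyperbolic reflection in the point $tu_i$ extends to a projective involution $\sigma_i$ that fixes the hyperplane $\Pi_i:=\{\langle x,u_i\rangle=1/t\}$ pointwise. It maps $B\setminus B_i$ into $B_i$.

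Let $G$ be the group generated by $\sigma_0,\ldots,\sigma_n$. Every reduced word beginning with $\sigma_i$ maps $B\setminus\bigcup_jB_j$ into $B_i$. Therefore the orbit $G\cdot0$ is infinite and discrete in $\Int B$, and its accumulation points form a non-empty set $\Lambda\subset\partial B\cap\bigcup_iB_i$. Let $Q$ be the closed convex hull of the orbit. Define $K$ as the closure of the set of points at hyperbolic distance at most $1$ from $Q\cap\Int B$. Then $K$ is $G$-invariant and $K\cap\partial B=\Lambda$.

Metric neighborhoods of convex sets in hyperbolic space are strictly convex, so $K$ is a strictly convex body. Each point of $\partial K\cap\Int B$ is touched from inside by a hyperbolic ball, which is a Euclidean ellipsoid. For $w\in\Lambda$, the body $K$ contains the hyperbolic $1$-neighborhood of the ray from $0$ to $w$, whose closure coincides near $w$ with a solid ellipsoid. Hence $\partial K$ is of class $C^1$. Since $K$ has all the symmetries of the regular simplex, its only possible center is the origin. But $K\cap(-\Lambda)=\emptyset$, so $K$ has no center.

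The hyperplanes $\Pi_i$ bound a simplex containing $B$ in its interior. Let $x\in\Pi_i$. The involution $\sigma_i$ fixes $x$ and preserves $K$, so it permutes the lines through $x$ that meet $K$. It acts on the lines through $x$ in the same way as the affine reflection, parallel to $\Pi_i$, in the line joining $x$ to $tu_i$. This reflection preserves each side of $\Pi_i$, and therefore it preserves $C_x$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding remarks}\label{sec:remarks}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The hypersurface must enclose the body}

Let $|a|>1$, and let $\psi$ be an even smooth function with small support and $\psi(0)=1$. For small $\varepsilon>0$, the equation
$$h(\nu)=1+\varepsilon\psi\big(h(\nu)-\langle a,\nu\rangle\big),\qquad\nu\in\Sph^{n-1},$$
defines the support function of a smooth convex body $K$. It is not an ellipsoid, because $h=1$ on an open set but not everywhere. A unit vector $\nu$ belongs to $N_x$ if and only if $\langle x,\nu\rangle\geq1+\varepsilon\psi(\langle x-a,\nu\rangle)$. When $x\perp x-a$, this condition is invariant under the reflection in the line $\R x$. Thus $K$ looks centrally symmetric from every point of the sphere with diameter $[0,a]$, apart from those that lie in $K$. For large $|a|$, the excluded points form an arbitrarily small fraction of the sphere.

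\subsection{Remaining questions}

The proof of Theorem~\ref{thm:general} uses the tangent hyperplanes of $S$, so it does not cover non-convex hypersurfaces that are only topologically embedded. In dimension $3$, the smoothness of $K$ serves only to exclude segments in $\partial K^\circ$ in Lemmas~\ref{lem:polynomial} and \ref{lem:crossing}. We expect that both restrictions can be removed.

The example of Theorem~\ref{thm:affine} relies on the flat faces of the simplex. We do not know whether the affine version of Conjecture~\ref{con:BG} holds when $S$ is strictly convex.

\end{document}
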